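\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\emphdef}[1]{\textbf{\emph{#1}}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Testing Map Isomorphism on Surfaces of Arbitrary Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Two graphs with $n$ edges are cellularly embedded on a surface, and no
  correspondence between them is given.  Does some homeomorphism of the
  surface take one onto the other?  On a fixed surface, this \emph{map
    isomorphism problem} is solvable in linear time.  When the genus~$g$ is
  part of the input, the best known bound was $O(n^2/\log n)$, and it has
  been conjectured that no truly subquadratic algorithm exists.

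  We disprove this conjecture with a deterministic algorithm running in
  $O(n+g\log^2g)$ time.  We also solve the transitive simultaneous conjugacy
  problem for $d$ permutations of $n$ points in $O(dn\log n+n\log^2n)$ time,
  and the unrestricted problem in $O(dn^{3/2}\log n)$ time.

  Like the graph isotopy test of Colin de Verdi\`ere and de
  Mesmay, our algorithm replaces a condition on all cycles with a small explicit
  family of tests.  We use the cube construction from
  computational group theory, so that each test can be run on all candidate
  isomorphisms at once.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

One of the first things one wants to know about two cell decompositions of a
surface is whether they are the same up to homeomorphism.  Such
decompositions are called \emph{maps}.  An isomorphism between two maps is
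determined by the image of a single flag, that is, of one incidence between
a vertex, an edge, and a face.  Trying every image gives a quadratic
algorithm.  This paper is about how much of that search is needed.

The question arises when one compares two meshes, looks for the symmetries of
a mesh, or removes duplicates from a census of maps.  On the sphere, it is the
core of the isomorphism test for planar graphs.

It also has a purely algebraic form.  A map is encoded by three permutations
of its flags, and two maps are isomorphic exactly when these triples are
simultaneously conjugate.  More generally, given permutations $a_1,\dots,a_d$
and $b_1,\dots,b_d$ of $n$ points, the \emph{simultaneous conjugacy problem}
asks for a permutation~$\tau$ such that $\tau^{-1}a_i\tau=b_i$ for all~$i$.
In the \emph{transitive} case, each tuple generates a transitive group.  This
case includes the equivalence of connected finite coverings of a graph or a
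surface, and the isomorphism of connected triangulations in any fixed
dimension.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Related Work}

For the sphere, the quadratic algorithm of Weinberg~\cite{w66} was improved to
$O(n\log n)$ by Hopcroft and Tarjan~\cite{ht73}, and to linear time by
Hopcroft and Wong~\cite{hw74}.  Kawarabayashi, Mohar, Nedela, and
Zeman~\cite{kmnz21} obtain linear time on every fixed surface by a sequence of
local reductions, with a constant that depends on the genus.  They also record
the conjecture that, for unconstrained genus, there is no \emph{truly
  subquadratic} algorithm, namely, none running in $O(n^{2-\varepsilon})$ time
with $\varepsilon>0$.

For transitive simultaneous conjugacy, an $O(dn^2)$ bound goes back to
Fontet~\cite{f77} and Hoffmann~\cite{h82}.  Sridhar~\cite{s89} announced an
$O(dn\log(dn))$-time algorithm, but Brodnik, Malni\v{c}, and
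Po\v{z}ar~\cite{bmp21} showed that it fails on some inputs.  They give an
algorithm running in $O(n^2\log d/\log n+dn\log n)$ time, and later an
$o(n^2)$ bound without transitivity, for fixed~$d$~\cite{bmp22}.  To our
knowledge, these are the best previous bounds, also for maps of arbitrary
genus.  Their method is the closest to ours.  From a failed candidate, they
extract a word that distinguishes two points; they evaluate it on the
remaining candidates and keep the smaller class.  The bottleneck is that the
word may have linear length.

Short words are a classical concern in computational group theory.  The
\emph{cubes} of Babai and Szemer\'edi~\cite{bs84} were used by Babai,
Cooperman, Finkelstein, and Seress~\cite{bcfs91} to build shallow Schreier
trees; see Seress~\cite[Section~4.4]{s03}.  The depth of these trees is
logarithmic in the order of the group, which gives near-linear algorithms for
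groups with a small base.  In our setting the group may have order~$n!$, so
this bound does not help directly.

Finally, Colin de Verdi\`ere and de Mesmay~\cite{cm14} decide in linear time
whether two embeddings of a graph are \emph{isotopic}.  There, the
correspondence between the edges is part of the input, so the isomorphism test
is immediate and the difficulty lies elsewhere.  Their strategy nonetheless
resembles ours; see Section~\ref{S:overview}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Our Results}

Our surfaces are compact, connected, and without boundary; they may be
non-orientable.  All algorithms are deterministic.  Inside $O(\cdot)$, $\log
x$ stands for $\max(1,\log_2x)$.

\begin{theorem}\label{T:maps}
  Given two maps with $n$ edges on a surface of genus~$g$, we can decide
  whether they are isomorphic, and compute an isomorphism if there is one, in
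  $O(n+g\log^2g)$ time.
\end{theorem}

The implied constant is absolute.  Since $g\le n$, the running time is always
$O(n\log^2n)$, which refutes the conjecture above.  It is linear, hence
optimal, for all $g=O(n/\log^2n)$.  For the four surfaces of nonnegative Euler
characteristic we quote the linear bound from~\cite{kmnz21}; the rest of the
proof, including the $O(n\log^2n)$ bound on all surfaces, does not depend on
that paper.

\begin{theorem}\label{T:perm}
  The transitive simultaneous conjugacy problem for $d$ permutations of
  $n$~points can be solved in $O(dn\log n+n\log^2n)$ time.  Within the same
  bound, we can compute at most $\log_2n$ permutations generating the
  centralizer, in the symmetric group, of a transitive group given by
  $d$~generators.
\end{theorem}

Without transitivity we do not reach near-linear time, but the problem is
still truly subquadratic.

\begin{theorem}\label{T:general}
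  The simultaneous conjugacy problem for $d$ arbitrary permutations of
  $n$~points can be solved in $O(dn^{3/2}\log n)$ time.
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Overview of the Techniques}\label{S:overview}

An isotopy between two embeddings imposes a condition on each of the
infinitely many cycles of the graph.  The key idea of~\cite{cm14} is that an
explicit family of linear total size suffices.  The fundamental cycles of a
spanning tree would be too long.  Instead, the tree is fattened into an
\emph{inner disk}, and each remaining edge is recorded by one crossing.  The
resulting family has no small faces, and is rigid up to a map automorphism.
One more fundamental cycle is then tested to pin down this automorphism, and
the conclusion spreads to the whole map by connectivity.

Map isomorphism has the same shape.  Some isomorphism sends a flag~$x$ to a
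flag~$x'$ if and only if the same words in the three permutations trace cycles
from~$x$ and from~$x'$.  Our plan resembles that of~\cite{cm14}, with the homotopy
test replaced by the test of whether a word closes up.  Their hyperbolic
geometry is not needed.

The new difficulty is that there are many candidates for~$x'$, and that long
cycles cannot be avoided.  For example, take a square grid on a cylinder of
circumference five and length~$\ell$, and glue its ends by a reflection.  The
row fixed by the reflection differs from the others, but only words of length
$\Omega(\ell)$ detect this.  Following such a word from every flag takes
quadratic time.

We maintain a set of candidate flags, and halve it in each round.  First, we
grow a spanning tree of translates of this set, which plays the role of the
inner disk.  Either the set gets halved, or we obtain the actions of all
fundamental cycles on the candidates in linear total time.  Second, we build a
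cube from these cycles.  In a general group, doubling a cube need not double
the number of points that it reaches.  Our main observation is that every such
failure exhibits a short word that halves the set of candidates.  So we never
build a cube with more elements than there are points.  Third, if the cube
reaches every candidate, we try one isomorphism.  If it is wrong, one
fundamental cycle proves so, and that cycle is now short enough to be tested
everywhere.

For Theorem~\ref{T:maps}, we form inner disks on the surface
itself, from a forest that is respected by all isomorphisms.  After the faces
with one or two sides are discarded, Euler's formula shows that the map has
shrunk by a constant factor.  Repeating this leaves an instance of
size~$O(g)$.

Section~\ref{S:prelim} fixes the terminology.  Theorems \ref{T:perm}
and~\ref{T:maps} are proved in Sections \ref{S:perm} and~\ref{S:maps},
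respectively, except for the four surfaces treated in Section~\ref{S:exc}.
Section~\ref{S:ext} contains Theorem~\ref{T:general} and an application to
triangulations.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{S:prelim}

\subsection{Background}

We work on a random access machine with words of logarithmic size.  A
permutation is stored as an array.

\paragraph*{Permutation systems.}

A \emphdef{system} $X$ consists of a finite set~$\Omega$ of \emphdef{points},
a finite alphabet of \emphdef{letters}, each acting as a permutation
of~$\Omega$, and a \emphdef{color} for each point.  Colors can be compared for
equality in constant time.  The system is \emphdef{uncolored} if there is only
one color.  A \emphdef{word} is a sequence of letters and inverses of letters.
Words act from left to right, and $x\cdot w$ is the image of the point~$x$
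under the word~$w$.  The system is \emphdef{connected} if this action is
transitive.

Let $X$ and~$X'$ be systems with the same alphabet.  An \emphdef{isomorphism}
from $X$ to~$X'$ is a bijection $\varphi$ between their points that preserves
the colors and satisfies $\varphi(x\cdot a)=\varphi(x)\cdot a$ for every
point~$x$ and every letter~$a$.  For uncolored systems, finding an isomorphism
is the simultaneous conjugacy problem, and the automorphism group is the
centralizer.  If $X$ is connected, an isomorphism is determined by the image
of one point.  In particular, the automorphisms of~$X$ act freely.

\paragraph*{Maps and flags.}

A surface of genus~$g$ has Euler characteristic $\chi=2-2g$ if it is
orientable, and $\chi=2-g$ otherwise.  A \emphdef{map} is a graph with at
least one edge, possibly with loops and multiple edges, embedded on a surface
so that every face is an open disk.

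The barycentric subdivision of a map with $n$ edges has $N=4n$ triangles,
called \emphdef{flags}.  The corners of a flag are a vertex, the midpoint of
an edge, and the center of a face.  Crossing the side opposite to one of these
corners defines involutions $s_0$, $s_1$, and~$s_2$, respectively.  The
vertices, edges, and faces of the map correspond to the orbits of $\langle
s_1,s_2\rangle$, $\langle s_0,s_2\rangle$, and $\langle s_0,s_1\rangle$.  The
\emphdef{flag graph} joins each flag~$x$ to each $x\cdot s_i$.  It is dual to
the subdivision, so it is embedded on the same surface.

We represent a map by this connected system with three letters~\cite{l82}.
An isomorphism of such systems induces a homeomorphism that takes one
subdivision to the other, triangle by triangle.  Conversely, a homeomorphism
taking one embedded graph onto the other induces an isomorphism of systems.
In this representation, an edge can be deleted, and a vertex of degree two
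can be suppressed, in constant time.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Matched Pairs and Tests}

Let $X$ and~$X'$ be systems with the same alphabet, on disjoint sets $\Omega$
and~$\Omega'$.  We let words act on $\Omega\cup\Omega'$.  A \emphdef{matched
  pair} of \emphdef{size}~$m\ge1$ consists of sets $T\subseteq\Omega$ and
$T'\subseteq\Omega'$, with $m$ points each, such that every isomorphism from
$X$ to~$X'$ maps $T$ onto~$T'$.  The condition is vacuous if there is no
isomorphism.

Given a matched pair, a \emphdef{test} is a property of a point $x\in T\cup
T'$ of one of the following forms, where $w$ is a word and $c$ is a color:
\[
  x\cdot w\in T\cup T',\qquad x\cdot w\text{ has color }c,\qquad x\cdot w=x.
\]
A test \emphdef{splits} the pair if it holds for some but not all points of
$T\cup T'$.  To \emph{find} a test means to compute its truth values on $T\cup
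T'$; the word~$w$ need not be written out.  An algorithm \emphdef{rejects}
when it has established that there is no isomorphism.

\begin{lemma}\label{L:halve}
  Given a matched pair of size~$m$ and a test that splits it, in $O(m)$ time
  we can either reject or compute a matched pair of size at most~$m/2$.
\end{lemma}
\begin{proof}
  Let $F\subseteq T$ and $F'\subseteq T'$ be the sets of points that pass the
  test.  Every isomorphism maps $F$ onto~$F'$, so we reject if $|F|\ne|F'|$.
  Otherwise $0<|F|<m$, because the test splits the pair.  Both $(F,F')$ and
  $(T\setminus F,T'\setminus F')$ are then matched pairs, and we keep the
  smaller one.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Isomorphisms of Permutation Systems}\label{S:perm}

We establish Theorem~\ref{T:perm} in a colored form, which
Section~\ref{S:maps} requires.

\begin{theorem}\label{T:colored}
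  Let $X$ and~$X'$ be connected systems with $n$ points each and the same
  $d$~letters.  In $O(dn\log n+n\log^2n)$ time, we can compute an isomorphism
  from $X$ to~$X'$ or reject.  Within the same bound, we can compute at most
  $\log_2n$ generators of the automorphism group of~$X$.
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Contracting a Spanning Tree}

The first step transfers the problem to a matched pair.  In group-theoretic
terms, it checks whether $T$ is a block of imprimitivity and, if so, computes
the Schreier generators of its stabilizer~\cite{s03}.  As with the inner disk
of~\cite{cm14}, we pay for the spanning tree once, rather than once per
fundamental cycle.

\begin{proposition}\label{P:tree}
  Let $X$ and~$X'$ be as in Theorem~\ref{T:colored}, and let $(T,T')$ be a
  matched pair of size~$m$.  In $O(dn)$ time, we can find either a test that
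  splits the pair, or both of the following:
  \begin{enumerate}
  \item a partition of the points of~$X$ into $q=n/m$ sets of size~$m$, on
    each of which the color is constant;
  \item connected uncolored systems $Y$ on~$T$ and $Y'$ on~$T'$, with the same
    $dq$ letters, each acting as some word of $X$ and~$X'$.
  \end{enumerate}
  In the second case, the isomorphisms from $Y$ to~$Y'$ are exactly the
  restrictions of the isomorphisms from $X$ to~$X'$, and each can be extended
  in $O(n)$ time.
\end{proposition}
\begin{proof}
  Put $U=T\cup T'$.  We build words $u_1,u_2,\dots$ such that the
  \emph{layers} $U_i=U\cdot u_i$ are pairwise disjoint.  The word $u_1$ is
  empty, and each later word extends an earlier one by a letter.  For each
  layer, we store the bijection $x\mapsto x\cdot u_i$ from $U$ to~$U_i$.  For
  each point of a layer, we store the index~$i$ and its preimage in~$U$.

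  Whenever a layer~$U_i$ is created, including~$U_1$, we check that its color
  is constant.  If it is not, and $c$ is one of its colors, the test
  ``$x\cdot u_i$ has color~$c$'' splits the pair, and we stop.

  For each layer~$U_i$ and each letter~$a$, we compute $U_i\cdot a$ in $O(m)$
  time.  There are three cases.
  \begin{itemize}
  \item If $U_i\cdot a$ is disjoint from all existing layers, it becomes a new
    layer~$U_j$, with $u_j=u_ia$.
  \item If $U_i\cdot a$ equals an existing layer~$U_j$, we create nothing.
  \item Otherwise $U_i\cdot a$ meets some layer~$U_j$ without being equal to
    it.  Both sets have $2m$ points, so $U_i\cdot a\not\subseteq U_j$.  Hence
    the test $x\cdot u_iau_j^{-1}\in U$ splits the pair, and we stop.
  \end{itemize}
  In the first two cases, the \emph{fundamental cycle}
  $\lambda_{i,a}=u_iau_j^{-1}$ permutes~$U$, and we read off this permutation
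  from the stored bijections in $O(m)$ time.  Since the layers are disjoint,
  there are at most $n/m$ of them, and the total time is $O(dn)$.

  Assume that no splitting test is found.  The union of the layers is then
  invariant under every letter.  It meets both connected systems, so it
  contains all their points.  Thus there are exactly $q=n/m$ layers, and the
  sets $T\cdot u_i$ form the required partition.  Let $Y$ and~$Y'$ be the
  systems in which the $\lambda_{i,a}$ act on $T$ and~$T'$.  By construction,
  \begin{equation}\label{E:cycle}
    (x\cdot u_i)\cdot a=(x\cdot\lambda_{i,a})\cdot u_j
    \qquad\text{for all }x\in U,\text{ where }U_j=U_i\cdot a.
  \end{equation}
  Any point of~$T$ is sent to any other one by a word of~$X$, which we may
  take without inverses because the letters have finite order.
  Applying~\eqref{E:cycle} to each letter of that word in turn shows that $Y$
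  is connected.  The same holds for~$Y'$.

  An isomorphism from $X$ to~$X'$ maps $T$ onto~$T'$ and commutes with all
  words, so it restricts to an isomorphism from $Y$ to~$Y'$.  Conversely, let
  $\psi$ be an isomorphism from $Y$ to~$Y'$.  Define $\varphi(x\cdot
  u_i)=\psi(x)\cdot u_i$ for $x\in T$.  This is a bijection extending~$\psi$.
  It preserves the colors, since it maps each point to a point of the same
  layer, and it commutes with the letters by~\eqref{E:cycle}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Shortening the Fundamental Cycles}

In this subsection and the next one, $Y$ and~$Y'$ are connected uncolored
systems on $T$ and~$T'$, with $m$ points each and the same $e$~letters.  We
fix a point $x_0\in T$.

A \emphdef{shortcut family} consists of words $g_1,\dots,g_k$, with
$k\le\log_2m$, and, for each $z\in T$, a product $v_z$ of at most $2k$ factors
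$g_i^{\pm1}$ such that $x_0\cdot v_z=z$.  We require $v_{x_0}$ to be empty.
The words $g_i$ may be very long; we store only the permutations of $T\cup T'$
induced by them and by their inverses.

\begin{proposition}\label{P:cube}
  In $O(em+m\log^2m)$ time, we can find either a shortcut family or a test of
  the form $x\cdot w=x$ that splits $(T,T')$.
\end{proposition}
\begin{proof}
  Consider the connected graph on~$T$ that joins $z$ to $z\cdot\lambda$ for
  each point~$z$ and each letter~$\lambda$.  We compute a spanning tree of it
  once, in $O(em)$ time.

  We construct the $g_i$ one at a time, starting with $k=0$.  Let
  \[
    C_k=\bigl\{\,g_k^{\varepsilon_k}\cdots g_1^{\varepsilon_1}\ :\
    \varepsilon_1,\dots,\varepsilon_k\in\{0,1\}\,\bigr\}
  \]
  be the \emph{cube}, regarded as a set of $2^k$ formal products.  We maintain
  the following invariant:
  \begin{equation}\label{E:inv}
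    \text{the $2^k$ points $x_0\cdot c$, for $c\in C_k$, are pairwise distinct.}
  \end{equation}
  It holds for $k=0$, and it implies $k\le\log_2m$.

  One iteration goes as follows.  Start from $R=\{x_0\}$, and replace $R$ with
  $R\cup R\cdot h$ for
  \[
    h=g_k,\ \dots,\ g_1,\ g_1^{-1},\ \dots,\ g_k^{-1},
  \]
  in this order.  Each new point records the point and the factor from which
  it was reached.  In $O((k+1)m)$ time, we obtain
  \[
    R=\{\,x_0\cdot c'c^{-1}\ :\ c,c'\in C_k\,\},
  \]
  together with a product $v_z$ of at most $2k$ factors for each $z\in R$.  If
  $R=T$, we have a shortcut family, and we stop.

  Otherwise, some edge of the spanning tree leaves~$R$, and we find it in
  $O(m)$ time.  It provides a point $z\in R$ and a letter or inverse
  letter~$\lambda$ such that $x_1=z\cdot\lambda$ is not in~$R$.  We list the
  points $x_1\cdot c$ for $c\in C_k$, by doubling a list $k$~times, and look
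  for a repetition.  This takes $O(m)$ time, since $2^k\le m$.
  \begin{itemize}
  \item Assume that $x_1\cdot c=x_1\cdot c'$ for distinct $c,c'\in C_k$.  The
    word $w=c'c^{-1}$ fixes~$x_1$.  By~\eqref{E:inv}, it does not fix~$x_0$.
    So the test $x\cdot w=x$ splits the pair.  As $w$ has at most $2k$
    factors, we evaluate it on $T\cup T'$ in $O(km)$ time, and we stop.
  \item Assume that the points $x_1\cdot c$ are pairwise distinct.  None of
    them equals a point $x_0\cdot c'$ with $c'\in C_k$, for otherwise
    $x_1=x_0\cdot c'c^{-1}$ would belong to~$R$.  Put $g_{k+1}=v_z\lambda$, so
    that $x_0\cdot g_{k+1}=x_1$.  Then \eqref{E:inv} holds for $k+1$.  We
    compute the actions of $g_{k+1}$ and its inverse on $T\cup T'$ in
    $O((k+1)m)$ time, and start the next iteration.
  \end{itemize}
  There are at most $1+\log_2m$ iterations, each taking $O(m\log m)$ time.
\end{proof}

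%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Fixing the Isomorphism}

With shortcuts available, a single wrong guess is enough to split the pair.

\begin{proposition}\label{P:fix}
  Given a shortcut family and a point $y_0\in T'$, in $O(em+m\log m)$ time we
  can find either an isomorphism from $Y$ to~$Y'$ that sends $x_0$ to~$y_0$,
  or a test of the form $x\cdot w=x$ that splits $(T,T')$.
\end{proposition}
\begin{proof}
  Define $\psi(z)=y_0\cdot v_z$ for each $z\in T$, in $O(m\log m)$ total time.
  In $O(em)$ time, check whether $\psi(z\cdot\lambda)=\psi(z)\cdot\lambda$ for
  every point~$z$ and every letter~$\lambda$.

  If all these equalities hold, the image of~$\psi$ is invariant under the
  letters, so it is all of~$T'$.  Since $|T|=|T'|$, the map $\psi$ is an
  isomorphism.

  If the equality fails for $z$ and~$\lambda$, consider the fundamental cycle
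  $w=v_z\,\lambda\,v_{z\cdot\lambda}^{-1}$.  It fixes~$x_0$ by definition of
  the shortcuts.  It does not fix~$y_0$, because $y_0\cdot
  v_z\lambda=\psi(z)\cdot\lambda$ differs from $y_0\cdot
  v_{z\cdot\lambda}=\psi(z\cdot\lambda)$.  It has at most $4k+1$ factors, so
  we can evaluate it on $T\cup T'$ in $O(m\log m)$ time.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{End of Proof}

\begin{proof}[Proof of Theorem~\ref{T:colored}]
  We start with the matched pair consisting of all the points of $X$ and
  of~$X'$.  In each round, we apply Proposition~\ref{P:tree}, then
  Proposition~\ref{P:cube} to the resulting systems $Y$ and~$Y'$, and then
  Proposition~\ref{P:fix} with an arbitrary~$y_0$.  Words of~$Y$ act as words
  of~$X$, so a test found for $Y$ and~$Y'$ is also a test for $X$ and~$X'$.

  As soon as one of the three steps finds a splitting test, we apply
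  Lemma~\ref{L:halve}, and either reject or begin a new round.  If none does,
  we have an isomorphism from $Y$ to~$Y'$, and we return its extension
  to~$X$.

  In a round with a pair of size~$m$, we have $em=dn$, so the round takes
  $O(dn+m\log^2m)$ time.  The size is at least halved from one round to the
  next.  There are thus at most $1+\log_2n$ rounds, and the total time is
  $O(dn\log n+n\log^2n)$.

  To compute the automorphism group, let $X'$ be a copy of~$X$.  Every test
  has the same value on a point and on its copy.  So we never reject, $T'$
  remains the copy of~$T$, and $T$ is invariant under all automorphisms.  We
  keep a list of the automorphisms found so far, which generate a group~$A$.
  When a round reaches Proposition~\ref{P:fix}, we compute the orbit of~$x_0$
  under~$A$.
  \begin{itemize}
  \item If this orbit is~$T$, we stop.  Every automorphism sends $x_0$
    into~$T$, so it agrees with an element of~$A$ on~$x_0$, and hence
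    everywhere.
  \item Otherwise, we take for $y_0$ the copy of a point of~$T$ outside this
    orbit.  A splitting test starts a new round.  An isomorphism extends to an
    automorphism outside~$A$; we add it to the list, recompute the orbit, and
    try again with the same shortcut family.
  \end{itemize}
  Each addition at least doubles~$|A|$, and $|A|\le n$ because the action is
  free.  So there are at most $\log_2n$ additions.  Altogether, we make
  $O(\log n)$ orbit computations and calls to Proposition~\ref{P:fix}, each
  taking $O(dn+n\log n)$ time.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Isomorphisms of Maps}\label{S:maps}

Theorem~\ref{T:colored} already tests map isomorphism in $O(n\log^2n)$ time.
We now confine the logarithmic factors to the genus.

\begin{theorem}\label{T:negative}
  Let $M$ and~$M'$ be maps with $N$ flags each and the same Euler
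  characteristic $\chi<0$.  Their flags may be colored with integers between
  $1$ and~$N$.  In $O(N+|\chi|\log^2|\chi|)$ time, we can compute a
  color-preserving isomorphism or reject.
\end{theorem}

On an oriented surface, coloring each flag by its orientation restricts the
search to orientation-preserving isomorphisms.  We ignore the given colors
until Section~\ref{S:compress}.  This is harmless, since a pair that is
matched for all isomorphisms is matched for the color-preserving ones.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{A Consequence of Euler's Formula}

The following lemma is a weak form of Hurwitz's bound on the order of a group
acting on a surface.  The argument on unit fractions is classical, and goes
back to Landau.

\begin{lemma}\label{L:euler}
  There is an absolute constant~$C$ with the following property.  Given two
  maps with $N$ flags each and Euler characteristic $\chi<0$, in $O(N)$ time
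  we can reject, or compute a matched pair of size at most $N/48$, or conclude
  that $N\le C|\chi|$.
\end{lemma}
\begin{proof}
  For a flag~$x$, let $p(x)$ and $r(x)$ be the numbers of flags at its vertex
  and in its face, respectively.  Color~$x$ with the pair $(p(x),r(x))$; all
  isomorphisms preserve these colors.  Euler's formula for the first map reads
  \begin{equation}\label{E:euler}
    \chi=\sum_x\Bigl(\frac1{p(x)}+\frac1{r(x)}-\frac14\Bigr).
  \end{equation}

  Starting from the pair of all flags, apply Proposition~\ref{P:tree} and
  Lemma~\ref{L:halve} as long as the size exceeds $N/48$ and a splitting test
  is found.  There are at most six halvings, so this takes $O(N)$ time.
  Unless we reject or reach size at most $N/48$, Proposition~\ref{P:tree}
  partitions the flags into $q<48$ sets of size $N/q$, with constant colors
  $(p_i,r_i)$.  By~\eqref{E:euler},
  \[
    |\chi|=\frac Nq\Bigl(\frac q4-\sum_{i=1}^q
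    \Bigl(\frac1{p_i}+\frac1{r_i}\Bigr)\Bigr).
  \]

  The sums of $2q$ unit fractions contain no infinite strictly increasing
  sequence.  Indeed, any sequence of such sums has a subsequence along which
  each denominator is nondecreasing.  Hence there is $\varepsilon_q>0$ such
  that every such sum less than $q/4$ is at most $q/4-\varepsilon_q$.  It
  follows that $N\le q|\chi|/\varepsilon_q$, and we take
  $C=\max_{q<48}q/\varepsilon_q$.
\end{proof}

The algorithm does not need to know~$C$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Construction of the Inner Disks}\label{S:disks}

Let $T$ be a nonempty set of flags of a map~$M$.  For each flag $x\notin T$,
define the \emph{parent} of~$x$ to be $x\cdot s_i$, where $i$ is the least
index such that $x\cdot s_i$ is closer to~$T$ than~$x$ in the flag graph.
These edges form a spanning forest of the flag graph, in which each tree
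contains exactly one element of~$T$, its \emphdef{root}.  We call it the
\emphdef{forest of~$T$}.  A breadth-first search computes it in linear time.
Its definition involves no choice, so an isomorphism that maps $T$ onto~$T'$
maps the forest of~$T$ to the forest of~$T'$.

\begin{lemma}\label{L:disks}
  Let $M$ have $N$ flags and Euler characteristic $\chi<0$.  In $O(N)$ time,
  we can compute a map $M_T$ on the same surface, with at most
  $12(|T|+|\chi|)$ flags, whose faces are labeled bijectively by~$T$.  Every
  isomorphism $\varphi$ from $M$ to a map~$M'$ induces an isomorphism from
  $M_T$ to $M'_{\varphi(T)}$, which sends the face labeled~$x$ to the face
  labeled~$\varphi(x)$.
\end{lemma}
\begin{proof}
  In the barycentric subdivision of~$M$, erase the edges crossed by the forest
  of~$T$.  The triangles of each tree merge into an open disk, its \emph{inner
    disk}, which we label by the root.  No vertex becomes isolated, since the
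  forest has no cycle.  We thus obtain a map with $|T|$ faces.

  Next, repeatedly delete a vertex of degree one together with its edge.  This
  keeps the number of faces, and keeps them open disks.  The outcome is the
  largest subgraph of minimum degree at least two, so it does not depend on
  the order of the deletions.  The graph cannot be reduced to a point or to a
  single cycle, since Euler's formula would then give $\chi>0$.  Finally,
  suppress all vertices of degree two, and call the resulting map~$M_T$.

  If $M_T$ has $V$ vertices and $E$ edges, then $3V\le2E$.  Therefore
  $\chi=V-E+|T|\le|T|-E/3$, and the number of flags is
  $4E\le12(|T|+|\chi|)$.  Each step takes linear time.

  The homeomorphism induced by~$\varphi$ preserves the subdivisions and the
  forests.  It therefore preserves the erased edges, the pruned trees, and the
  suppressed vertices, which proves the last assertion.
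\end{proof}

In the language of~\cite{cm14}, we take the boundary of a neighborhood of the
flag graph, with a crossover on each edge outside the forest, and simplify it
until no outer face has one or two sides.  The pruning is the usual one for
reduced cut loci~\cite{ew05}.

\begin{proposition}\label{P:small}
  Under the hypotheses of Theorem~\ref{T:negative}, in $O(N)$ time we can
  either reject or compute a matched pair of size $O(|\chi|)$.
\end{proposition}
\begin{proof}
  Put $M_0=M$ and $M'_0=M'$.  Assume that $M_i$ and~$M'_i$ have been built,
  with $N_i$ flags each.  If $N_i\le48|\chi|$, we stop.  Otherwise we apply
  Lemma~\ref{L:euler} to them.  If it rejects, so do we, and if it concludes
  that $N_i\le C|\chi|$, we stop.  In the remaining case, it gives a matched
  pair $(T_i,T'_i)$ of size at most $N_i/48$, and we put
  \[
    M_{i+1}=(M_i)_{T_i},\qquad M'_{i+1}=(M'_i)_{T'_i}.
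  \]
  We reject if these maps have different numbers of flags.  By
  Lemma~\ref{L:disks} and induction, every isomorphism from $M$ to~$M'$
  induces one from $M_i$ to~$M'_i$ for each~$i$, so all rejections are
  correct.  Moreover,
  \[
    N_{i+1}\le N_i/4+12|\chi|\le N_i/2.
  \]
  The process therefore takes $O(N)$ time, and stops at some index~$j$ with
  $N_j=O(|\chi|)$.

  Send each flag of $M_{i+1}$ to the label of its face, which is a flag
  of~$M_i$, and similarly for~$M'_{i+1}$.  These projections commute with the
  induced isomorphisms.  Composing them, we project all the flags of $M_j$
  and~$M'_j$ to nonempty sets $T$ and~$T'$ of flags of $M$ and~$M'$.  Every
  isomorphism from $M$ to~$M'$ maps $T$ onto~$T'$.  We reject if
  $|T|\ne|T'|$; otherwise $(T,T')$ is a matched pair of size at most~$N_j$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
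\subsection{Encoding the Inner Disks}\label{S:compress}

The maps $M_i$ serve only to locate a small matched pair.  They lose
information, so we now return to the original colored maps.

\begin{proposition}\label{P:compress}
  Under the hypotheses of Theorem~\ref{T:negative}, let $(T,T')$ be a matched
  pair of size~$m$.  In $O(N)$ time, we can compute connected systems $Z$
  and~$Z'$, with two letters and $O(m+|\chi|)$ points, that are isomorphic if
  and only if the colored maps $M$ and~$M'$ are.  An isomorphism from $Z$
  to~$Z'$ yields one from $M$ to~$M'$ in $O(N)$ time.
\end{proposition}
\begin{proof}
  We describe~$Z$; the system~$Z'$ is built in the same way.  Consider the
  forest of~$T$.  For each root~$x$, list the flags of its tree as
  $x=x_1,\dots,x_h$ in depth-first preorder, visiting children in the order
  $s_0,s_1,s_2$.  Call $i$ the \emph{rank} of~$x_i$.

  Scan the flags $x_i\cdot s_t$ in lexicographic order of $(i,t)$.  The
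  \emph{neighbor list} of~$x$ starts with~$x$, and continues with the roots of
  the other trees met during this scan, each written once, in order of first
  appearance.  The \emph{code} of~$x$ is the string that records, for each
  $(i,t)$ in the same order:
  \begin{itemize}
  \item the color of~$x_i$;
  \item the position, in the neighbor list of~$x$, of the root of the tree
    containing $x_i\cdot s_t$;
  \item the rank of $x_i\cdot s_t$ in that tree.
  \end{itemize}
  All lists and codes are computed in $O(N)$ total time.

  We claim that a bijection $\psi\colon T\to T'$ extends to an isomorphism of
  colored maps if and only if it preserves the codes and maps each neighbor
  list, entry by entry, to the corresponding list.  The condition is necessary
  because the construction involves no choice.  Conversely, assume that it
  holds.  Send the flag of rank~$i$ in the tree of~$x$ to the flag of rank~$i$
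  in the tree of~$\psi(x)$.  Equal codes have equal lengths, so this is a
  bijection.  The first item shows that it preserves the colors.  The other
  two show that it commutes with each~$s_t$.  This proves the claim.

  The codes of both maps have total length $O(N)$, and their symbols are
  integers between $1$ and~$N$.  We sort them together in $O(N)$
  time~\cite[Section~3.2]{ahu74}, and replace each with an integer
  \emph{name}, so that two codes have the same name if and only if they are
  equal.

  The points of~$Z$ are the pairs $(x,y)$ such that $y$ is in the neighbor
  list of~$x$.  This relation is symmetric, because the $s_t$ are involutions.
  The first letter sends $(x,y)$ to~$(y,x)$.  The second letter replaces $y$
  with the next entry of the list of~$x$, cyclically.  The color of $(x,y)$
  consists of the name of the code of~$x$ and of one bit telling whether
  $x=y$.  Since the flag graph is connected, so is~$Z$.

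  The cycles of the second letter correspond to the roots, and the bit marks
  the first entry of each list.  So an isomorphism from $Z$ to~$Z'$ induces a
  bijection $\psi\colon T\to T'$ that preserves the codes and the positions in
  the lists.  Because it commutes with the first letter, it sends $(x,y)$ to
  $(\psi(x),\psi(y))$.  Thus the isomorphisms from $Z$ to~$Z'$ correspond
  exactly to the bijections of the claim.  As $(T,T')$ is matched, these
  correspond to all isomorphisms of colored maps.

  It remains to count the points of~$Z$.  The pairs with $x\ne y$ are the
  oriented edges of a simple graph on~$T$.  This graph is obtained from the
  flag graph by contracting the trees and deleting loops and parallel edges,
  so it embeds on the surface.  By Euler's formula, it has at most
  $3(m+|\chi|)$ edges.  Hence $Z$ has at most $m+6(m+|\chi|)$ points.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
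\subsection{End of Proof}

\begin{proof}[Proof of Theorem~\ref{T:negative}]
  In $O(N)$ time, Propositions \ref{P:small} and~\ref{P:compress} either
  reject or produce connected systems $Z$ and~$Z'$ with two letters and
  $O(|\chi|)$ points.  We reject if their sizes differ.  Otherwise,
  Theorem~\ref{T:colored} decides in $O(|\chi|\log^2|\chi|)$ time whether they
  are isomorphic.  An isomorphism between them gives one from $M$ to~$M'$ in
  $O(N)$ additional time.
\end{proof}

Since $N=4n$ and $|\chi|\le2g$, this proves Theorem~\ref{T:maps} whenever
$\chi<0$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Disconnected Systems and Higher Dimensions}\label{S:ext}

\paragraph*{Disconnected systems.}

We combine Theorem~\ref{T:perm}, for large components, with the classical
quadratic canonical form, for small ones.

\begin{proof}[Proof of Theorem~\ref{T:general}]
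  Compute the connected components of both uncolored systems in $O(dn)$ time.
  For each~$m$, the two systems must have the same number~$k$ of components
  with $m$~points, and we have to pair these into isomorphic components.
  There are two ways to do so.

  First, we can pair them greedily, with at most $k^2$ applications of
  Theorem~\ref{T:perm}.  This takes $O(k^2dm\log^2m)$ time.

  Second, for each component and each of its points, we can number the
  component by a breadth-first search from that point, trying the letters in a
  fixed order, and write down the resulting $d$ permutations.  The
  lexicographically least of these $m$ strings is a complete isomorphism
  invariant of the component.  Computing and radix sorting all these
  invariants takes $O(kdm^2)$ time.

  For each~$m$, we use the method with the smaller bound.  Its cost is at most
  the geometric mean of the two bounds, which is $O(d(km)^{3/2}\log m)$.  The
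  numbers $km$ add up to~$n$, so the total time is $O(dn^{3/2}\log n)$.
\end{proof}

\paragraph*{Triangulations.}

A \emph{triangulation} of dimension~$D$ is a set of $D$-simplices, some of
whose facets are glued in pairs by affine maps.  It is \emph{connected} if its
dual graph is.  The standard isomorphism test, which also underlies
isomorphism signatures~\cite{b11}, tries every starting simplex and takes
quadratic time.

\begin{corollary}\label{C:triang}
  For fixed~$D$, combinatorial isomorphism of connected triangulations of
  dimension~$D$ with $n$ simplices can be tested in $O(n\log^2n)$ time.
\end{corollary}
\begin{proof}
  Take as points the $(D+1)!\,n$ simplices equipped with an ordering of their
  vertices.  There are $D$ letters that exchange two consecutive vertices.  A
  further letter crosses the facet spanned by the first $D$ vertices, carrying
  their ordering through the gluing; it acts as the identity if that facet is
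  not glued.  This system is connected.  An isomorphism of two such systems is
  the same as a bijection between the simplices, and between their vertices,
  that respects the gluings.  We conclude by Theorem~\ref{T:perm}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Exceptional Surfaces}\label{S:exc}

The remaining cases of Theorem~\ref{T:maps} are the sphere, the projective
plane, the torus, and the Klein bottle.  Lemma~\ref{L:euler} has no analogue
there, since these surfaces carry maps with arbitrarily large automorphism
groups.  Theorem~\ref{T:colored} still applies, and gives $O(n\log^2n)$ time.
For the linear bound, we use the following known result.

\begin{theorem}[Kawarabayashi et al.~\cite{kmnz21}]
  For every fixed closed surface, orientable or not, one can decide whether
  two maps with $n$ edges on that surface are isomorphic, and find an
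  isomorphism if they are, in $O(n)$ time.
\end{theorem}

We apply it to four surfaces only, so the constant is absolute.  The proof of
Theorem~\ref{T:maps} is complete.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusion}

Map isomorphism can be tested in near-linear time on all surfaces, and in
linear time unless the genus is within a factor $\log^2n$ of the number of
edges.  We do not know whether linear time is always possible.  The term
$g\log^2g$ is dominated by the cube construction, which forms logarithmically
many products of logarithmic length.

Our algorithm does not compute a canonical form, because the tests that it
finds depend on the choice of the point~$x_0$.  A near-linear canonical form
for connected systems would make Theorem~\ref{T:general} near-linear as well,
and would be useful for the enumeration of maps and triangulations.

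Finally, the isotopy test of~\cite{cm14} can be run without a given
correspondence between two cellularly embedded graphs, by trying each
orientation-preserving isomorphism in turn.  It would be interesting to know
whether homotopy tests can be made to halve the set of candidates, as our
tests do.

\end{document}
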